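\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}

\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\Zbar}{\bar{\mathbb{Z}}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\im}{\operatorname{Im}}

\title{Unbounded denominators for Picard modular groups}
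\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of the unbounded denominators conjecture for the Picard modular groups in $\SU(n,1)$, for every $n\geq 2$ and every imaginary quadratic field.

In detail, a modular form on a subgroup of finite index whose Fourier--Jacobi coefficients are algebraic is a congruence form exactly when these coefficients have bounded denominators. We deduce that a subgroup of finite index is a congruence subgroup as soon as it is one along every modular curve through a single cusp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most subgroups of finite index in $\SL_2(\Z)$ are not congruence subgroups, and it is an old problem to tell from a modular form which kind of group it belongs to. Atkin and Swinnerton-Dyer \cite{asd} observed that the Fourier expansion appears to give the answer: a form with algebraic coefficients should have bounded denominators only if it is a congruence form. After partial results, for example \cite{kl} and \cite{ll}, this unbounded denominators conjecture was proved by Calegari, Dimitrov and Tang \cite{cdt}.

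The same question can be asked on any Shimura variety with a cusp. For an irreducible non-cocompact arithmetic lattice in a simply connected algebraic group of hermitian type and real rank at least two, there is nothing to prove, because every subgroup of finite index is a congruence subgroup \cite{rag1}, \cite{rag2}, \cite{prag}. Apart from $\SL_2(\Z)$ this leaves one family, the Picard modular groups in $\SU(n,1)$ with $n\geq 2$. These have many noncongruence subgroups, since they have subgroups of finite index with infinite abelianisation \cite{shim2}. Their modular forms have Fourier--Jacobi expansions, whose coefficients are theta functions on CM abelian varieties. The algebraicity and integrality of such expansions have been studied for congruence subgroups by Shimura \cite{shim1}, Larsen \cite{lar} and Finis \cite{fin}. To our knowledge it has not been decided, for any Picard modular group, whether integrality characterises the congruence forms.

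We show here that it does, for all of them. Together with \cite{cdt}, this answers the question for every irreducible non-cocompact arithmetic lattice of hermitian type.

To state the result, let $E\subset\C$ be an imaginary quadratic field and $\delta\in E$ a purely imaginary element with $\im\delta>0$. Let $B$ be a positive definite hermitian form on $E^{n-1}$, where $n\geq2$. The corresponding unitary group $G/\Q$, with $G(\R)\cong\SU(n,1)$, acts on
$$\fX=\{(z,u)\in\C\times\C^{n-1}:\ 2\im z>|\delta|B(u,u)\}.$$
A modular form for an arithmetic subgroup of $G(\Q)$ has an expansion
$$f(z,u)=\sum_{m\geq0}\theta_m(u)q^m,\qquad q^m=e^{2\pi imz},$$
in which $m$ runs over rational numbers with a common denominator. For $v\in E^{n-1}$ put
$$a(m,v)=e^{-\pi m|\delta|B(v,v)}\theta_m(v).$$
Following Shimura, we call $f$ \emph{algebraic} if all the $a(m,v)$ are algebraic numbers.\footnote{This holds exactly when the $\theta_m$, viewed as sections of line bundles on a CM abelian variety, are defined over $\Qbar$. Likewise the $a(m,v)$ are algebraic integers exactly when these sections extend to the abelian scheme over $\Zbar$. See (\ref{theta}).}

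\begin{thm*}
Let $f$ be an algebraic modular form for an arithmetic subgroup of $G(\Q)$. The following are equivalent.
\begin{enumerate}
\item The form $f$ is modular for a congruence subgroup.
\item For each $v\in E^{n-1}$, the numbers $a(m,v)$ have a common denominator as $m$ varies.
\item The numbers $a(m,v)$ have a common denominator as both $m$ and $v$ vary.
\end{enumerate}
\end{thm*}

The heart of this is that (3) implies (1). We take the theorem of \cite{cdt} as an input, and do not need a version of its holonomy bounds in several variables. It shows that $f$ is a congruence form along each modular curve through the cusp at infinity. This is not yet enough, because the stabiliser of $f$ need not be a normal subgroup and the hypothesis concerns only one cusp of the noncongruence cover.

The main new step is to carry the hypothesis to other cusps. Any two cusps are joined by a modular curve, and we expand $f$ in the directions normal to it. Integrality of $f$ at $p$ then becomes a system of divided congruences between elliptic modular forms and their derivatives. By the irreducibility of the Igusa tower, these congruences survive any change of cusp that is trivial at $p$. Since we may choose a different curve for each $p$, we find that $f|g$ has bounded denominators whenever $g\in G(\Q)$ is close to $1$ at a certain finite set of primes.

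This supplies enough normality to work with the congruence kernel. Modulo the part of it which fixes all these $f|g$, long root elements at two different primes commute, and we deduce that the quotient is trivial. This last argument is a variant of the criterion of commuting lifts of Prasad and Rapinchuk \cite{prap}.

The implication from (2) to (1) has a consequence that does not mention modular forms. Let $\ell$ be the isotropic line belonging to the cusp at infinity. Each hyperbolic plane $W\supset\ell$ gives a subgroup $H_W=\SU(W)\cong\SL_2$ of $G$.

\begin{thm*}
An arithmetic subgroup $\Gamma\subset G(\Q)$ is a congruence subgroup if and only if $\Gamma\cap H_W(\Q)$ is a congruence subgroup of $H_W(\Q)$ for every hyperbolic plane $W\supset\ell$.
\end{thm*}

Our method depends on the presence of a cusp. We prove nothing about cocompact lattices, where one would have to use expansions at CM points instead.

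\section{Fourier--Jacobi expansions}

\subsection{Picard modular forms}

\subsubsection{}
A hermitian space over $E$ of signature $(n,1)$ with $n\geq2$ is isotropic. After changing the sign of the form we may therefore write it as $V=E\oplus E^{n-1}\oplus E$, with vectors $y=(y_0,y_*,y_\infty)$ and
$$\langle y,y'\rangle=\delta^{-1}(y_0\bar y'_\infty-y_\infty\bar y'_0)-B(y_*,y'_*),\qquad B(u,v)=\sum_{i=1}^{n-1}b_iu_i\bar v_i,$$
where $b_i\in\Q_{>0}$. Let $G=\SU(V)$, and let $G(\Z)$ and $G(\Zp)$ be the stabilisers of $\cO_E^{n+1}$ and of its completion at $p$. The group $G$ is simply connected and $G(\R)$ is not compact, so $G(\Q)$ is dense in $G(\Af)$ by strong approximation.

We identify $\xi=(z,u)\in\fX$ with the positive vector $(z,u,1)$. For $g\in G(\R)$ we define $g\cdot\xi\in\fX$ and $j(g,\xi)\in\C^\times$ by $g\xi=j(g,\xi)\,(g\cdot\xi)$. A \emph{modular form} of weight $k\in\Z_{\geq0}$ is a holomorphic function on $\fX$ which is fixed by some arithmetic subgroup of $G(\Q)$ under
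$$(f|g)(\xi)=j(g,\xi)^{-k}f(g\cdot\xi).$$
It is a \emph{congruence form} if it is fixed by a congruence subgroup.

\subsubsection{}
\label{subgroups}
Let $P$ be the stabiliser of $\ell=E\cdot(1,0,0)$. The rational points of its unipotent radical $U$ are the elements
$$\nu(v,r):(z,u)\mapsto\Bigl(z+\delta B(u,v)+\tfrac{\delta}{2}B(v,v)+r,\ u+v\Bigr),\qquad v\in E^{n-1},\ r\in\Q.$$
For a hyperbolic plane $W\subset V$, let $H_W\subset G$ be the subgroup acting trivially on $W^\perp$. The plane $W_0=\{y_*=0\}$ gives $H=H_{W_0}=\SL_2$, which acts by
$$\begin{pmatrix}a&b\\c&d\end{pmatrix}\cdot(z,u)=\Bigl(\frac{az+b}{cz+d},\frac{u}{cz+d}\Bigr),\qquad j=cz+d.$$
We write $h(c)=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$.

Any two distinct isotropic lines span a hyperbolic plane, and $U(\Q)$ permutes the isotropic lines other than $\ell$ simply transitively. So the hyperbolic planes through $\ell$ are the $\nu W_0$ with $\nu\in U(\Q)$. For $c\in\Q^\times$, the Bruhat decomposition says that
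$$U\times P\longrightarrow G,\qquad(\nu,b)\mapsto\nu\,h(c)\,b$$
is an open immersion over $\Q$ whose image contains $G(\Q)\setminus P(\Q)$.

\subsubsection{}
\label{expansion}
A \emph{theta function of index} $m\in\Q$ is an entire function $\theta$ on $\C^{n-1}$ such that
$$\theta(u+\lambda)=\exp\bigl(\pi m|\delta|(2B(u,\lambda)+B(\lambda,\lambda))\bigr)\theta(u)$$
for all $\lambda$ in some lattice of $E^{n-1}$. It is zero if $m<0$ and constant if $m=0$. We put $\theta^*(v)=e^{-\pi m|\delta|B(v,v)}\theta(v)$.

A modular form $f$ is fixed by $\nu(0,N)$ for some integer $N\geq1$, and by $\nu(\lambda,0)$ for all $\lambda$ in some lattice. Hence
$$f=\sum_{m\in N^{-1}\Z_{\geq0}}\theta_m(u)q^m,$$
where $\theta_m$ is a theta function of index $m$ for a lattice independent of $m$. With $a(m,v)=\theta_m^*(v)$ we have
$$f_v(z):=(f|\nu(v,0))(z,0)=\sum_ma(m,v)q^m.$$

Let $b\in P(\Q)$. The factor $j(b)\in E^\times$ is constant, and $b\,\nu(v,0)$ sends $(z,0)$ to $\nu(v',0)\cdot(sz+r,0)$ for some $v'\in E^{n-1}$, $s\in\Q_{>0}$ and $r\in\Q$. Therefore
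\begin{equation}
\label{parabolic}
(f|b)_v(z)=j(b)^{-k}f_{v'}(sz+r).
\end{equation}

\subsection{Integral theta functions}
The facts in this subsection are standard; compare \cite{shim1}, \cite{fin} and \cite{bk}. We prove them in the form we shall use.

\subsubsection{}
\label{models}
Let $N\geq1$, and let $\Lambda\subset E^{n-1}$ be an $\cO_E$-lattice on which the imaginary part of $2|\delta|B/N$ takes values in $2\Z$. Every lattice contains such a $\Lambda$. Put $A=\C^{n-1}/\Lambda$, and let $L$ be the line bundle with hermitian form $2|\delta|B/N$ and trivial semicharacter. It is symmetric and rigidified at the origin. The sections of $L^d$ are the theta functions of index $d/N$ for $\Lambda$.

The abelian variety $A$ is isogenous to a power of a CM elliptic curve. It therefore has a model $\cA$ which is an abelian scheme over the integers $\cO_F$ of a number field $F\subset\C$ \cite{st}. Enlarging $F$ as needed, we may assume that $\cO_E$ acts on $\cA$, that $L$ comes from a rigidified line bundle $\cL$ on $\cA$, and that the formal completion of $\cA$ along the zero section has coordinate ring $\cO_F[[t]]=\cO_F[[t_1,\dots,t_{n-1}]]$.

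Fix linear coordinates $x=(x_1,\dots,x_{n-1})$ on $\C^{n-1}=\operatorname{Lie}A$ which are rational for the $\Qbar$-structure of $A$. Isogenies are defined over $\Qbar$, so the same coordinates serve for every $\Lambda$. We have $\Qbar[[x]]=\Qbar[[t]]$.

Finally choose a generator of $\cL$ on the formal completion which lifts the rigidification. In the analytic trivialisation of $L$ it is a formal power series $\vartheta\in\C[[x]]$ with constant term $1$.

\begin{lem}
\label{theta}
The series $\vartheta$ lies in $\Qbar[[x]]$, and the following hold for $\theta\in H^0(A,L^d)$.
\begin{enumerate}
\item The section $\theta$ is defined over $\Qbar$ if and only if $\theta^*(v)\in\Qbar$ for all $v\in E^{n-1}$, if and only if its Taylor series lies in $\Qbar[[x]]$.
\item Suppose this is so, and let $\fp$ be a finite place of $\Qbar$. Then
$$\|\theta\|_\fp:=\sup_{v\in E^{n-1}}|\theta^*(v)|_\fp$$
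is the largest $\fp$-adic absolute value of a coefficient of $\theta/\vartheta^d\in\Qbar[[t]]$. It is at most $1$ exactly when $\theta$ is a $\fp$-integral section of $\cL^d$.
\item For two such sections, $\|\theta\theta'\|_\fp=\|\theta\|_\fp\|\theta'\|_\fp$.
\end{enumerate}
\end{lem}

\begin{proof}
For nonzero $\alpha\in\cO_E$ there is an isomorphism $[\alpha]^*L\cong L^{\alpha\bar\alpha}$ which is the identity in the analytic trivialisations. It is the unique isomorphism respecting the rigidifications, so it is defined over $\Qbar$ and extends to $\cL$.

It follows that $\vartheta(\alpha x)/\vartheta(x)^{\alpha\bar\alpha}\in\Qbar[[x]]$. So if $l_i$ is the homogeneous part of degree $i\geq1$ of $\log\vartheta$, then $(\alpha^i-\alpha\bar\alpha)l_i$ has algebraic coefficients. Take $\alpha\notin\R$ with $|\alpha|>1$. Then $\alpha^i\neq\alpha\bar\alpha$ for all $i$, and so $\vartheta\in\Qbar[[x]]$.

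For $v\in E^{n-1}$ let $\epsilon_v$ be the vector in the fibre of $L$ at the torsion point $v$ which is given by $e^{\pi|\delta|B(v,v)/N}$ in the analytic trivialisation. The value of the section $\theta$ at this point is $\theta^*(v)\epsilon_v^d$. If $v\in\Lambda$ then $\epsilon_v$ is the rigidification, and the isomorphism above takes $\epsilon_{\alpha v}$ to $\epsilon_v^{\alpha\bar\alpha}$. Choosing $\alpha$ with $\alpha v\in\Lambda$, we see that $\epsilon_v$ generates the fibre of $\cL$ over $\Zbar$.

Thus the values $\theta^*(v)$ and the Taylor coefficients are two families of linear functionals on $H^0(A,L^d)$ defined over $\Qbar$. Each family has trivial common kernel, and so spans the dual space. This gives (1).

For (2) and (3), scale a nonzero $\theta$ so that it is $\fp$-integral with nonzero reduction. The special fibre of $\cA$ is geometrically integral. Hence the reduction has a nonzero formal expansion at the origin, and it is nonzero at some torsion point of order prime to $\fp$, which lifts to a torsion point of $A$. So both quantities in (2) are equal to $1$. For the same reason a product of two nonzero reductions is nonzero, which gives (3).
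\end{proof}

\subsection{Main theorem}

\subsubsection{}
\label{definitions}
A modular form $f$ is \emph{algebraic} if all $a(m,v)$ lie in $\Qbar$, and \emph{integral} if they lie in $\Zbar$. It is \emph{bounded} if it has a nonzero integer multiple which is integral. Products of integral forms are integral, because $(ff')_v=f_vf'_v$.

For a $q$-series with algebraic coefficients, $\|\cdot\|_\fp$ denotes the supremum of their $\fp$-adic absolute values. For an algebraic form we put
$$\|f\|_\fp=\sup_v\|f_v\|_\fp=\sup_m\|\theta_m\|_\fp.$$
By \eqref{parabolic}, the group $P(\Q)$ preserves the algebraic forms, and
\begin{equation}
\label{parabolic norm}
\|f|b\|_\fp\leq|j(b)|_\fp^{-k}\|f\|_\fp\qquad(b\in P(\Q)).
\end{equation}
In particular $U(\Q)$ preserves the integral forms.

\begin{thm}
\label{main}
For an algebraic modular form $f$ the following are equivalent.
\begin{enumerate}
\item $f$ is a congruence form.
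\item For every $v\in E^{n-1}$ the series $f_v$ has bounded denominators.
\item $f$ is bounded.
\end{enumerate}
\end{thm}

\subsubsection{}
\label{classical}
Recall that an elliptic modular form on a congruence subgroup with algebraic coefficients has its coefficients in a number field, and that they have bounded denominators. Its translates under $\SL_2(\Z)$ again have algebraic coefficients. Applied to $f_v$, the first fact shows that (1) implies (2). We prove that (3) implies (1) in \S3 and \S4, and that (2) implies (3) in \S5.

\section{Changing the cusp}

\subsection{Review of elliptic modular forms}
We need two results about forms in one variable. The first is \cite[Theorem 1.0.1]{cdt}.

\begin{thm}[Calegari--Dimitrov--Tang]
\label{cdt}
Let $F$ be a holomorphic modular form of integral weight $k$ for a subgroup of finite index in $\SL_2(\Z)$. If its expansion at infinity lies in $\Zbar[[q^{1/N}]]$ for some $N$, then $F$ is modular for a congruence subgroup.
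\end{thm}

The theorem is stated there with coefficients in $\Z$, and the extension to $\Zbar$ is noted in the same paper. Indeed $F/\eta^{2k}$ is an algebraic function of the Legendre parameter, regular and unbranched away from $0,1,\infty$. So the coefficients of $F$ lie in a number field, and its Galois conjugates are again modular for subgroups of finite index. One then applies the case of $\Z$ to the traces of integral multiples of $F$.

The second result is a consequence of Katz's theory of divided congruences. Put $\partial=q\,d/dq$.

\begin{lem}
\label{katz}
Let $F_1,\dots,F_s$ be holomorphic modular forms on $\Gamma(M)$ with algebraic coefficients, of arbitrary weights, and let $Q_1,\dots,Q_s\in\Qbar[T]$. Write $M=p^aM_0$ with $p\nmid M_0$, and let $\gamma\in\SL_2(\Z)$ satisfy $\gamma\equiv1\pmod{p^a}$. Then for every place $\fp$ above $p$,
$$\Bigl\|\sum_iQ_i(\partial)(F_i|\gamma)\Bigr\|_\fp=\Bigl\|\sum_iQ_i(\partial)F_i\Bigr\|_\fp,$$
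where $\gamma$ acts on each $F_i$ in its own weight.
\end{lem}

\begin{proof}
Suppose first that the $Q_i$ are constants. We may assume $M_0\geq3$. After multiplying $\gamma$ by an element of $\Gamma(M)$, we may also assume $\gamma\equiv1\pmod{p^{3a}}$. The substitution $z\mapsto p^az$ preserves the norms. It replaces the $F_i$ by forms on $\Gamma_1(p^{2a})\cap\Gamma(M_0)$, and $\gamma$ by an element of $\Gamma(p^{2a})$.

Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Qp$. Let $\mathbf V$ be Katz's $\cO$-algebra of generalised $p$-adic modular functions of full level $M_0$, with a fixed value of the Weil pairing. We use the following properties \cite[Chapter V]{katz}, which hold for every $p$.

The $q$-expansion map $\mathbf V\to\cO[[q^{1/M_0}]]$ is injective with flat cokernel. A form of any weight on $\Gamma_1(p^{2a})\cap\Gamma(M_0)$ with coefficients in $\cO[1/p]$ defines an element of $\mathbf V[1/p]$ with the same $q$-expansion. The group $\SL_2(\Z/M_0)$ acts on $\mathbf V$ through the level structure, compatibly with the action of $\Gamma(p^{2a})$ on these forms.

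By the first property, $\mathbf V$ is the unit ball of $\mathbf V[1/p]$ for $\|\cdot\|_\fp$. So $\gamma$ acts by an isometry, which proves this case.

In general, for $F$ of weight $k$ write $\partial F=\mathsf DF+\frac{k}{12}E_2F$. The Serre derivative $\mathsf D$ takes modular forms to modular forms and commutes with $\gamma$. Also $\partial E_2=(E_2^2-E_4)/12$. Hence there are finitely many $\Phi_r$, each a finite sum of forms of various weights on $\Gamma(M)$, such that
$$\sum_iQ_i(\partial)F_i=\sum_rE_2^r\Phi_r,\qquad\sum_iQ_i(\partial)(F_i|\gamma)=\sum_rE_2^r(\Phi_r|\gamma).$$
The series $E_2$ is a uniform $p$-adic limit of modular forms of level one with rational coefficients \cite[\S2.1]{serre}, and these are fixed by $\gamma$. Replace $E_2$ by such a form, apply the first case, and pass to the limit.
\end{proof}

\subsection{Expansion along a modular curve}

\subsubsection{}
\label{taylor}
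Let $f$ be a modular form of weight $k$. Expand it around $u=0$ in the coordinates of (\ref{models}):
$$f=\sum_If_I(z)x^I,$$
where $I$ runs over multi-indices. The coefficient of $q^m$ in $f_I$ is the coefficient of $x^I$ in $\theta_m$. By the formula for the action of $H$,
$$(f|\gamma)_I=f_I|\gamma\qquad(\gamma\in H(\Q)),$$
where $\gamma$ acts on $f_I$ in weight $k+|I|$. Thus $f_I$ is a modular form of this weight for the stabiliser of $f$ in $\SL_2(\Z)$. It is holomorphic at every cusp, since no $f|\gamma$ has terms with $m<0$.

\begin{lem}
\label{curves}
Let $f$ be bounded. For every hyperbolic plane $W\supset\ell$, the form $f$ is fixed by a congruence subgroup of $H_W(\Q)$.
\end{lem}

\begin{proof}
Write $W=\nu W_0$ with $\nu\in U(\Q)$. Replacing $f$ by a multiple of $f|\nu$, we may assume that $W=W_0$ and that $f$ is integral.

Choose $N$ and $\Lambda$ as in (\ref{models}) so that $\theta_m\in H^0(A,L^{mN})$ for all $m$. By (\ref{theta}) we have $\theta_m=\vartheta^{mN}g_m$ with $g_m\in\Zbar[[t]]$. Modulo terms of degree greater than $|I|$,
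$$\vartheta^{mN}\equiv\sum_{i\leq|I|}\binom{mN}{i}(\vartheta-1)^i.$$
So the coefficient of $x^I$ in $\theta_m$ lies in the $\Zbar$-span of the coefficients of $x^I$ in the series $(\vartheta-1)^it^J$ with $i,|J|\leq|I|$. These are finitely many algebraic numbers which do not depend on $m$. Hence $f_I$ has bounded denominators, and by (\ref{cdt}) it is fixed by some $\Gamma(M_I)$.

Let $\Sigma$ be the stabiliser of $f$ in $\SL_2(\Z)$. Its closure in $\SL_2(\hat\Z)$ is open, so there is an $M$ such that $\Gamma(M)\subset\Sigma\,\Gamma(M')$ for every $M'$. Taking $M'=M_I$, we see that $\Gamma(M)$ fixes every $f_I$. It therefore fixes $f$.
\end{proof}

The next proposition moves integrality at one prime from one cusp of the modular curve to another.

\begin{prop}
\label{step}
Let $f$ be integral, let $p$ be a prime, and let $c,r\geq1$ be integers with $p\nmid r$. Suppose that $h(rc)$ fixes $f$. Then $f|h(c)$ is algebraic, and $\|f|h(c)\|_\fp\leq1$ for every $\fp$ above $p$.
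\end{prop}

\begin{proof}
By (\ref{curves}), some $\Gamma(M)\subset\SL_2(\Z)$ fixes $f$. Let $p^a$ be the exact power of $p$ dividing $M$. Choose an integer $s$ with $s\equiv1\pmod r$ and $s\equiv0\pmod{p^a}$, and put $\gamma=h(sc)$. Then $\gamma\equiv1\pmod{p^a}$ and $f|h(c)=f|\gamma$. Write
$$f|\gamma=\sum_m\theta'_mq^m.$$
The forms $f_I|\gamma$ have algebraic coefficients by (\ref{classical}). So each $\theta'_m$ has an algebraic Taylor series, and $f|\gamma$ is algebraic by (\ref{theta}).

Choose $N,\Lambda,t,\vartheta$ for $f$ as in the previous proof. For any $m\in\Q$, define $\vartheta^{-mN}\in\Qbar[[t]]$ by the binomial series. The coefficient of $t^J$ in $x^I\vartheta^{-mN}$ is $Q_{I,J}(m)$ for a polynomial $Q_{I,J}\in\Qbar[T]$, and $Q_{I,J}=0$ unless $|I|\leq|J|$. Hence the coefficients of $t^J$ in
$$\sum_m\theta_m\vartheta^{-mN}q^m\qquad\text{and}\qquad\sum_m\theta'_m\vartheta^{-mN}q^m$$
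are the finite sums
$$\sum_IQ_{I,J}(\partial)f_I\qquad\text{and}\qquad\sum_IQ_{I,J}(\partial)(f_I|\gamma).$$
The first has norm at most $1$ by (\ref{theta}), since $f$ is integral. By (\ref{katz}) so does the second. In other words $\theta'_m\vartheta^{-mN}$ is a power series in $t$ with $\fp$-integral coefficients, for every $m$.

The functions $\theta'_m$ need not belong to the pair $(N,\Lambda)$, but this does no harm. Fix $m$, an integer $d\geq1$ with $dmN\in\Z$, and an $\cO_E$-lattice $\Lambda'\subset\Lambda$ for which $\theta'_m$ is a theta function. Apply (\ref{models}) to $(N,\Lambda')$, obtaining $\cA'$, $\cL'$ and $t'$. The natural isogeny extends to a map $\cA'\to\cA$, and $\cL'$ is the pullback of $\cL$. So the $t_i$ are integral power series in $t'$ without constant term, and we may use the same series $\vartheta$ as the formal generator of $\cL'$.

Now $(\theta'_m)^d$ is a section of the $dmN$-th power of the line bundle on $\C^{n-1}/\Lambda'$, and $(\theta'_m)^d/\vartheta^{dmN}$ has $\fp$-integral coefficients in $t'$. By (\ref{theta}) we get $\|(\theta'_m)^d\|_\fp\leq1$, and hence $\|\theta'_m\|_\fp\leq1$.
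\end{proof}

\subsection{Translates of a bounded form}

\begin{prop}
\label{translates}
Let $f$ be bounded. There are a finite set of primes $S$ and a compact open subgroup $K_S\subset\prod_{p\in S}G(\Qp)$ such that $f|g$ is bounded for every $g$ in the group
$$G_S=\{g\in G(\Q):\ \text{the image of $g$ in $\textstyle\prod_{p\in S}G(\Qp)$ lies in }K_S\}.$$
\end{prop}

\begin{proof}
We may assume that $f$ is integral. Choose a normal subgroup $\Gamma\subset G(\Z)$, of finite index $c$, which fixes $f$. It contains the $c$-th power of every element of $G(\Z)$, and in particular it contains $h(c)$.

By strong approximation the closure $K$ of $\Gamma$ in $G(\Af)$ is open. So $K=K_S\times\prod_{p\notin S}G(\Zp)$ for some finite set $S$. We take $S$ large enough that $G(\Zp)$ is hyperspecial for $p\notin S$. Let $K_p$ be the projection of $K$ to $G(\Qp)$.

Fix $g\in G_S$ and a prime $p$. There is an element $b_p\in P(\Qp)$ with $g\in K_pb_p$. Indeed, if $p\in S$ or $g\in G(\Zp)$ we take $b_p=1$. For the finitely many other primes we use the Iwasawa decomposition.

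Since $\Gamma$ is dense in $K_p$ and $h(c)\in K_p$, the coset $\Gamma g$ contains elements $g'$ which are arbitrarily close to $h(c)b_p$ in $G(\Qp)$. By (\ref{subgroups}), if $g'$ is close enough then
$$g'=\nu\,h(c)\,b,\qquad\nu\in U(\Q),\ b\in P(\Q),$$
with $\nu$ close to $1$ and $b$ close to $b_p$ in the $p$-adic topology. We may thus arrange that $\nu\in G(\Zp)$, and that $j(b)$ is a unit above $p$ if $b_p=1$.

The form $f|\nu$ is integral. Since $\nu\in G(\Zp)$, there is an integer $r\geq1$ prime to $p$ such that
$$\nu h(r)\nu^{-1}=1+r\,\nu(h(1)-1)\nu^{-1}$$
lies in $G(\Z)$. Its $c$-th power lies in $\Gamma$, so $h(rc)$ fixes $f|\nu$. We may now apply (\ref{step}) to $f|\nu$, and then \eqref{parabolic norm}. We find that $f|g=f|g'$ is algebraic, and that
$$\|f|g\|_\fp\leq|j(b)|_\fp^{-k}\qquad\text{for all }\fp\mid p.$$
For given $p$ the right-hand side takes at most two values, and for all but finitely many $p$ it equals $1$. So $f|g$ is bounded.
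\end{proof}

\section{The congruence kernel}

\subsection{Review of the arithmetic completion}

\subsubsection{}
\label{completion}
Let $\hat G$ be the completion of $G(\Q)$ for the topology in which the arithmetic subgroups form a basis of neighbourhoods of $1$. It is a locally profinite group, and there is an exact sequence
$$1\longrightarrow C\longrightarrow\hat G\stackrel{\pi}{\longrightarrow}G(\Af)\longrightarrow1$$
in which $C$ is profinite and $\pi$ is open and proper. The action of $G(\Q)$ on modular forms extends to an action of $\hat G$ with open stabilisers. A form is a congruence form exactly when $C$ fixes it.

For a hyperbolic plane $W$, let $\hat H_W$ be the closure of $H_W(\Q)$ in $\hat G$, and put $C_W=C\cap\hat H_W$. By properness and strong approximation, $\pi$ induces an isomorphism of topological groups
$$\hat H_W/C_W\cong H_W(\Af).$$
The group $C_W$ lies in the closure of every congruence subgroup of $H_W(\Q)$. For $g\in G(\Q)$ we have $gC_Wg^{-1}=C_{gW}$.

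For an isotropic line $\ell'$, let $Z_{\ell'}\cong\mathbb G_a$ be the centre of the unipotent radical of its stabiliser. It lies in $H_W$ for every $W\supset\ell'$. Every subgroup of finite index in $\Z$ is a congruence subgroup, so $\pi$ maps the closure of $Z_{\ell'}(\Q)$ isomorphically onto $Z_{\ell'}(\Af)$. In this way we regard $Z_{\ell'}(\Qp)$ as a subgroup of $\hat G$. Conjugation by $g\in G(\Q)$ takes it to $Z_{g\ell'}(\Qp)$.

\subsubsection{}
\label{inputs}
Let $p$ be split in $E$. Then $G(\Qp)\cong\SL_{n+1}(\Qp)$, and $H(\Qp)$ is the subgroup $\SL_2(\Qp)$ attached to a root $\alpha$. We use two known theorems.

First, $G$ has the congruence subgroup property over $\Z[1/p]$. That is, for every compact open subgroup $K^p\subset G(\Af^p)$, the profinite completion of $G(\Q)\cap K^p$ is $K^p$. Indeed $G$ is isotropic over $\Q$, and the sum of its ranks over $\R$ and $\Qp$ is at least two. So the congruence kernel for $\{\infty,p\}$ is central by Raghunathan \cite{rag1}, \cite{rag2}, and then trivial by Prasad and Raghunathan \cite{prag}.

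Second, the Steinberg group $\operatorname{St}_{n+1}(\Qp)$ is the universal central extension of the abstract group $\SL_{n+1}(\Qp)$. The kernel is generated by Steinberg symbols. These lie in the perfect subgroup $\operatorname{St}_\alpha$ generated by the root groups of $\pm\alpha$ \cite[\S\S6--7]{stein}.

\subsection{Generation by modular curves}
The proof of the following proposition adapts the method of commuting lifts from \cite{prap}. Note that $C'$ is not assumed to be normal in $\hat G$.

\begin{prop}
\label{generation}
Let $p\neq p'$ be primes split in $E$. Let $K^{pp'}\subset G(\Af^{p,p'})$ be a compact open subgroup, and put $\Delta=G(\Q)\cap K^{pp'}$. Let $C'\subset C$ be a closed subgroup which is normalised by $\Delta$ and contains $C_W$ for every hyperbolic plane $W\supset\ell$. Then $C'=C$.
\end{prop}

\begin{proof}
The closure $\hat\Delta$ of $\Delta$ in $\hat G$ is the preimage of $K^{pp'}\times G(\Qp)\times G(\Q_{p'})$, and $C'$ is normal in it. Putting $\cE=\hat\Delta/C'$ and $D=C/C'$, we get an extension
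$$1\longrightarrow D\longrightarrow\cE\stackrel{\pi}{\longrightarrow}K^{pp'}\times G(\Qp)\times G(\Q_{p'})\longrightarrow1.$$
We must show that $D=1$.

Let $\cG_p\subset\cE$ be the closed subgroup generated by the images of the groups $Z_{\ell'}(\Qp)$ with $\ell'\in\Delta\ell$. It is normalised by $\Delta$, and so is normal in $\cE$. Its image under $\pi$ is a noncentral normal subgroup of $G(\Qp)$, and so equals $G(\Qp)$. Define $\cG_{p'}$ in the same way.

We first show that $\cG_p$ and $\cG_{p'}$ commute. Let $\ell',\ell''\in\Delta\ell$. If they are equal then $Z_{\ell'}(\Qp)$ and $Z_{\ell''}(\Q_{p'})$ already commute in $\hat G$. Otherwise they span a hyperbolic plane $W$. Both groups then lie in $\hat H_W$ and their images in $G(\Af)$ commute, so their commutators lie in $C_W$. The plane $W$ is a $\Delta$-translate of a plane through $\ell$, so $C_W\subset C'$, as required.

Next we show that $D\subset\cG_p$. Put $K^p=K^{pp'}\times G(\Z_{p'})$, and let $\cE_p\subset\cE$ be the preimage of $K^p\times G(\Qp)$. This is an open subgroup, so $G(\Q)\cap K^p$ has dense image in it. The quotient $\cE_p/\cG_p$ is an extension of $K^p$ by $D/(D\cap\cG_p)$, and in particular it is profinite. By the congruence subgroup property (\ref{inputs}), the map from $G(\Q)\cap K^p$ extends to a continuous surjection
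$$K^p\longrightarrow\cE_p/\cG_p.$$
Its composite with the projection to $K^p$ is the identity. So the projection is injective, which means that $D\subset\cG_p$. Thus $\cG_p$ is the full preimage of $G(\Qp)$.

By symmetry $D\subset\cG_{p'}$, so $D$ commutes with $\cG_p$. Hence
$$1\longrightarrow D\longrightarrow\cG_p\longrightarrow\SL_{n+1}(\Qp)\longrightarrow1$$
is a central extension. Since $C_{W_0}\subset C'$, the isomorphism $\hat H_{W_0}/C_{W_0}\cong H(\Af)$ gives a continuous splitting $\sigma:H(\Qp)\to\cG_p$. On $Z_\ell(\Qp)$ it is the lift chosen in (\ref{completion}).

Let $\phi:\operatorname{St}_{n+1}(\Qp)\to\cG_p$ be the homomorphism given by the universal property. On $\operatorname{St}_\alpha$ it differs from the map induced by $\sigma$ by a homomorphism to the central subgroup $D$. This homomorphism is trivial, because $\operatorname{St}_\alpha$ is perfect. So $\phi$ kills the Steinberg symbols, and it induces a splitting $\phi:\SL_{n+1}(\Qp)\to\cG_p$ which extends $\sigma$.

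This splitting is continuous on the root group of $\alpha$, and hence by conjugation on every root group. An element near $1$ is a product of a fixed sequence of root elements which depend continuously on it. So $\phi$ is continuous, and its image $\{y\in\cG_p:\phi(\pi(y))=y\}$ is closed.

Now $\cG_p=D\times\phi(\SL_{n+1}(\Qp))$, and the second factor is the commutator subgroup of $\cG_p$. It is therefore a closed subgroup normalised by $\Delta$, and it contains $Z_\ell(\Qp)$. By the definition of $\cG_p$ it is all of $\cG_p$. So $D=1$.
\end{proof}

\subsection{Bounded forms are congruence forms}

\subsubsection{}
\label{three one}
We can now prove that (3) implies (1) in (\ref{main}). Let $f$ be bounded, and take $S$ and $K_S$ from (\ref{translates}). Choose distinct primes $p,p'\notin S$ which are split in $E$, and put
$$K^{pp'}=K_S\times\prod_{l\notin S\cup\{p,p'\}}G(\Z_l),\qquad\Delta=G(\Q)\cap K^{pp'}\subset G_S.$$
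Let $C'$ be the subgroup of $C$ which fixes $f|g$ for every $g\in\Delta$. It is closed and normalised by $\Delta$. Each such $f|g$ is bounded by (\ref{translates}). So by (\ref{curves}) and (\ref{completion}) it is fixed by $C_W$ for every $W\supset\ell$. By (\ref{generation}) we conclude that $C'=C$. In particular $C$ fixes $f$, so $f$ is a congruence form.

\section{Uniformity of denominators and the congruence criterion}

\subsection{A theta series}
To finish we need a supply of bounded forms. We start from a classical one, the restriction of a Siegel theta constant to the ball; compare \cite{shim2}. Write $\e(w)=e^{2\pi iw}$.

\begin{lem}
\label{seed}
There is an integral modular form $f^\circ$ of weight $8$ whose constant term $\theta_0$ is nonzero.
\end{lem}

\begin{proof}
Put
$$\varphi(u)=\sum_{r\in\Z^{n-1}}\e\Bigl(\delta\sum_ib_i\bigl(r_i^2-2r_iu_i+\tfrac12u_i^2\bigr)\Bigr),\qquad
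\Theta(z,u)=\sum_{\alpha\in\cO_E}\varphi(\alpha u)q^{\alpha\bar\alpha}.$$
Translating $u_i$ by $\Z$ and by $(2b_i|\delta|^2)^{-1}\delta\Z$ shows that $\varphi$ is a theta function of index $1$. Up to an exponential factor it is a product of Jacobi theta functions, with arguments $2\delta b_iu_i$ and moduli $2\delta b_i$. So it vanishes along hyperplanes $u_i=w$ with $w\in E$. On the abelian variety of (\ref{models}) its divisor is therefore a sum of torsion translates of abelian subvarieties, and is defined over $\Qbar$.

Hence $\kappa\varphi$ is an integral section for some $\kappa\in\C^\times$. The numbers $a(m,v)$ attached to $\kappa\Theta$ are $\sum_{\alpha\bar\alpha=m}\kappa\varphi^*(\alpha v)$, and they are algebraic integers by (\ref{theta}). Also $\varphi(0)>0$. It remains to show that $\Theta^8$ is modular of weight $8$, for then we may take $f^\circ=(\kappa\Theta)^8$.

Give the $\Q$-vector space $V$ the symplectic form $\psi=\operatorname{tr}_{E/\Q}(\delta\langle\ ,\ \rangle)$. It is the direct sum of the Lagrangians
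$$X=0\oplus\Q^{n-1}\oplus E,\qquad Y=E\oplus\delta\Q^{n-1}\oplus0.$$
Write the elements of $V\otimes_\Q\C$ as pairs $(y,\tilde y)\in\C^{n+1}\oplus\C^{n+1}$, so that $\tilde y=\bar y$ on $V$. For $\xi=(z,u)\in\fX$ put
$$\lambda_\xi(\tilde y)=z\tilde y_\infty-\tilde y_0-\delta\sum_ib_iu_i\tilde y_i,\qquad\mathcal F_\xi=\C\xi\oplus\ker\lambda_\xi.$$
Then $\mathcal F_\xi$ is Lagrangian, and $g\mathcal F_\xi=\mathcal F_{g\cdot\xi}$ for $g\in G(\R)$.

The projection of $(\alpha\xi,\tilde y)\in\mathcal F_\xi$ to $X_\C$ has coordinates $\alpha$, $\tilde\alpha=\tilde y_\infty$ and $r_i=(\alpha u_i+\tilde y_i)/2$. So $\mathcal F_\xi$ is the graph of a symmetric map $Z_\xi:X_\C\to Y_\C$. Substituting $\tilde y_i=2r_i-\alpha u_i$ gives, for $w=(\alpha,\tilde\alpha,r)$,
$$\tfrac12\psi(Z_\xi w,w)=z\alpha\tilde\alpha+\delta\sum_ib_i\bigl(r_i^2-2r_i\alpha u_i+\tfrac12\alpha^2u_i^2\bigr).$$
The imaginary part is positive definite on $X_\R$ when $u=0$, and hence for all $\xi$ by equivariance. So $\xi\mapsto Z_\xi$ maps $\fX$ to the Siegel upper half space, equivariantly for $G\to\operatorname{Sp}(V,\psi)$. The function $\Theta$ is the pullback of the theta constant of the lattice $\Z^{n-1}\oplus\cO_E\subset X$. The eighth power of this theta constant is a Siegel modular form of weight $4$ and level $2$.

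The Siegel factor of automorphy of $g$ is the determinant of $g:\mathcal F_\xi\to\mathcal F_{g\cdot\xi}$ in the coordinates $(\alpha,\tilde\alpha,r)$. We may equally use $(\alpha,\tilde y_\infty,\tilde y_*)$, because the change of coordinates has constant determinant. The line $\C\xi$ contributes $j(g,\xi)$. So does $\ker\lambda_\xi$, since $\det\bar g=1$ and $\lambda_{g\cdot\xi}\circ\bar g=j(g,\xi)^{-1}\lambda_\xi$. The factor is thus $j^2$, and $\Theta^8$ has weight $8$.
\end{proof}

\begin{lem}
\label{jets}
Let $\Sigma$ be a dense subgroup of $G(\R)$, and let $\xi\in\fX$. The functions $f^\circ|g$ with $g\in\Sigma$ span the space of $1$-jets of holomorphic functions at $\xi$.
\end{lem}

\begin{proof}
By continuity we may assume that $\Sigma=G(\R)$. The spans at the various points are then permuted transitively by $G(\R)$, and each contains a jet with nonzero value. The stabiliser of $\xi$ acts irreducibly on the jets which vanish at $\xi$. So if the lemma is false, the span has dimension one at every point.

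In that case any two translates of $f^\circ$ have constant ratio. As $G(\R)$ is perfect, it fixes $f^\circ$. But $j(\cdot,\xi)^8$ is nontrivial on the stabiliser of $\xi$, so $f^\circ(\xi)=0$ for every $\xi$, a contradiction.
\end{proof}

\subsection{Completion of the proof}

\subsubsection{}
We prove that (2) implies (3) in (\ref{main}). Let $f$ have weight $k$ and satisfy (2).

The group $G_S$ attached to $f^\circ$ by (\ref{translates}) is dense in $G(\R)$, by strong approximation. So by (\ref{jets}) there are integral forms $F_0,\dots,F_n$ of weight $8$ such that the $F_i/F_0$, for $1\leq i\leq n$, are local coordinates at some point. In particular these ratios are algebraically independent.

They and $f^8/F_0^k$ are rational functions on a Baily--Borel compactification \cite{bb}, which has dimension $n$. So there is a relation
$$\sum_{i=0}^dR_if^i=0,\qquad R_d\neq0,\quad d\geq1,$$
in which the $R_i$ are homogeneous polynomials in $F_0,\dots,F_n$ and all terms have the same weight. Such a relation can be tested on the numbers $a(m,v)$, so it is a system of linear equations over $\Qbar$ for the coefficients of the polynomials. We may therefore take these coefficients in $\Zbar$, and then the $R_i$ are integral forms.

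Fix a finite place $\fp$ and $v\in E^{n-1}$. By hypothesis $\|f_v\|_\fp$ is finite, and $\|\cdot\|_\fp$ is multiplicative on series of finite norm. The series $(R_d)_vf_v$ satisfies a monic equation whose coefficients have norm at most $1$. Hence
$$\|(R_d)_v\|_\fp\,\|f_v\|_\fp\leq1.$$

Let $\rho$ be a nonzero Fourier--Jacobi coefficient of $R_d$, and choose $v_0$ with $\rho^*(v_0)\neq0$. The inequality gives $|\rho^*(v)\theta_m^*(v)|_\fp\leq1$ for all $m$ and $v$. By (\ref{theta}),
$$|\rho^*(v_0)|_\fp\,\|\theta_m\|_\fp\leq\|\rho\|_\fp\|\theta_m\|_\fp=\|\rho\theta_m\|_\fp\leq1.$$
This holds for all $m$ and $\fp$, so $\rho^*(v_0)f$ is integral and $f$ is bounded. Together with (\ref{classical}) and (\ref{three one}), this completes the proof of (\ref{main}).

\subsection{Congruence subgroups}
To pass from forms to groups, we check that there are enough algebraic forms to detect any arithmetic subgroup.

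\begin{prop}
\label{enough}
There is a neat congruence subgroup $\Gamma_1\subset G(\Z)$ with the following property. For every subgroup $\Gamma\subset\Gamma_1$ of finite index, finitely many algebraic modular forms for $\Gamma$, of a common weight, embed $\Gamma\backslash\fX$ in a projective space.
\end{prop}

\begin{proof}
The algebraic congruence forms are stable under $P(\Q)$, by \eqref{parabolic}. They are stable under $\SL_2(\Z)$, by (\ref{classical}), (\ref{taylor}) and (\ref{theta}). By the Bruhat decomposition they are stable under $G(\Q)$. In particular every $f^\circ|g$ with $g\in G(\Q)$ is an algebraic congruence form.

Consider the finite sets of these translates which are stable under $G(\Z)$. The locus where such a set fails to span the $1$-jets is Zariski closed in $G(\Z)\backslash\fX$. By (\ref{jets}) and noetherianity it is empty for a large enough set. Moreover $f^\circ|g$ does not vanish at the cusp $g^{-1}\ell$, and there are finitely many cusps modulo $G(\Z)$. So we can choose translates $F_0,\dots,F_s$ which span the $1$-jets at every point of $\fX$ and have no common zero at any cusp. Let $\Gamma_1\subset G(\Z)$ be a neat congruence subgroup which fixes them.

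Let $X^*$ be the Baily--Borel compactification of $\Gamma\backslash\fX$. It is a normal projective variety, obtained by adding finitely many points. The $F_i$ define a morphism $\Phi:X^*\to\mathbb P^s$. It is finite, because $\Phi^*\cO(1)$ is ample, and it is unramified away from the cusps.

The homogeneous relations among the $F_i$ are defined over $\Qbar$. Hence so are the image of $\Phi$ and its normalisation $X'$. The cusps have codimension $n\geq2$, so by purity of the branch locus $X^*\to X'$ is \'etale over the smooth locus of $X'$. A finite \'etale cover of a variety defined over $\Qbar$ is itself defined over $\Qbar$. Taking normalisations, we obtain a model of $X^*$ and $\Phi$ over $\Qbar$.

For large $d$, the $\Qbar$-rational sections of $\Phi^*\cO(d)$ embed $X^*$. Such a section is a modular form $f$ of weight $8d$ which is integral over the ring $\Qbar[F_0,\dots,F_s]$. So each $f_v$ is algebraic over the field of Puiseux series in $q$ with coefficients in $\Qbar$. That field is algebraically closed, so $f$ is an algebraic form.
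\end{proof}

\begin{thm}
Let $\Gamma\subset G(\Q)$ be an arithmetic subgroup. Then $\Gamma$ is a congruence subgroup if and only if $\Gamma\cap H_W(\Q)$ is a congruence subgroup of $H_W(\Q)$ for every hyperbolic plane $W\supset\ell$.
\end{thm}

\begin{proof}
The condition is clearly necessary. Suppose that it holds. It is inherited by $\Gamma\cap\Gamma_1$, so we may assume that $\Gamma\subset\Gamma_1$.

Let $f$ be one of the forms given by (\ref{enough}). Take $v\in E^{n-1}$ and put $\nu=\nu(v,0)$. Then $f_v$ is modular for $\nu^{-1}(\Gamma\cap H_{\nu W_0}(\Q))\nu$, which is a congruence subgroup of $\SL_2(\Q)$. So $f_v$ has bounded denominators by (\ref{classical}), and $f$ is a congruence form by (\ref{main}).

Hence some congruence subgroup $\Gamma_2\subset\Gamma_1$ fixes all the forms of (\ref{enough}). These forms separate the $\Gamma$-orbits in $\fX$, so $\Gamma_2$ preserves each orbit. Since $\Gamma_1$ acts freely on $\fX$, it follows that $\Gamma_2\subset\Gamma$.
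\end{proof}

\begin{thebibliography}{99}

\bibitem{asd}
Atkin, A.O.L., Swinnerton-Dyer, H.P.F.
\emph{Modular forms on noncongruence subgroups}, Combinatorics, Proc. Sympos. Pure Math. XIX, Amer. Math. Soc., 1971, 1--25.

\bibitem{bb}
Baily, W.L., Borel, A.
\emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966), 442--528.

\bibitem{bk}
Bannai, K., Kobayashi, S.
\emph{Algebraic theta functions and the $p$-adic interpolation of Eisenstein--Kronecker numbers}, Duke Math. J. 153 (2010), 229--295.

\bibitem{cdt}
Calegari, F., Dimitrov, V., Tang, Y.
\emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025), 627--702.

\bibitem{fin}
Finis, T.
\emph{Divisibility of anticyclotomic $L$-functions and theta functions with complex multiplication}, Ann. of Math. 163 (2006), 767--807.

\bibitem{katz}
Katz, N.M.
\emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976), 459--571.

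\bibitem{kl}
Kurth, C.A., Long, L.
\emph{On modular forms for some noncongruence subgroups of $\SL_2(\Z)$}, J. Number Theory 128 (2008), 1989--2009.

\bibitem{lar}
Larsen, M.J.
\emph{Arithmetic compactification of some Shimura surfaces}, The zeta functions of Picard modular surfaces, Publications CRM, Montreal, 1992, 31--45.

\bibitem{ll}
Li, W.-C.W., Long, L.
\emph{Fourier coefficients of noncongruence cuspforms}, Bull. Lond. Math. Soc. 44 (2012), 591--598.

\bibitem{prag}
Prasad, G., Raghunathan, M.S.
\emph{On the congruence subgroup problem: determination of the ``metaplectic kernel''}, Invent. Math. 71 (1983), 21--42.

\bibitem{prap}
Prasad, G., Rapinchuk, A.S.
\emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. 292 (2016), 216--246.

\bibitem{rag1}
Raghunathan, M.S.
\emph{On the congruence subgroup problem}, Publ. Math. IH\'ES 46 (1976), 107--161.

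\bibitem{rag2}
Raghunathan, M.S.
\emph{On the congruence subgroup problem, II}, Invent. Math. 85 (1986), 73--117.

\bibitem{serre}
Serre, J.-P.
\emph{Formes modulaires et fonctions z\^eta $p$-adiques}, Modular functions of one variable III, Lecture Notes in Math. 350, Springer, 1973, 191--268.

\bibitem{st}
Serre, J.-P., Tate, J.
\emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968), 492--517.

\bibitem{shim1}
Shimura, G.
\emph{The arithmetic of automorphic forms with respect to a unitary group}, Ann. of Math. 107 (1978), 569--605.

\bibitem{shim2}
Shimura, G.
\emph{Automorphic forms and the periods of abelian varieties}, J. Math. Soc. Japan 31 (1979), 561--592.

\bibitem{stein}
Steinberg, R.
\emph{Lectures on Chevalley groups}, Yale University, 1968; University Lecture Series 66, Amer. Math. Soc., 2016.

\end{thebibliography}
\end{document}
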